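\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}[1]{[\![#1]\!]}

\title[Cyclicity and plurisubharmonic functions]{Cyclicity and plurisubharmonic functions in the Dirichlet spaces of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the cyclic vectors of the Dirichlet space of the unit ball of $\mathbb C^d$, and of every standard Dirichlet-type space strictly between it and the Drury--Arveson space. A function $f$ is cyclic if and only if the constant $1$ can be approximated, in a first order energy, by logarithmically plurisubharmonic functions that are bounded by multiples of $|f|$. Nothing is assumed about the smoothness, the argument or the boundary zeros of $f$.

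The main step is a minorant theorem: every nonzero bounded logarithmically plurisubharmonic function of finite energy majorizes a nonzero function of the space. This also characterizes the sets of uniqueness.
\end{abstract}
\maketitle

\section{Introduction}

Let $\B$ be the open unit ball of $\mathbb C^d$. For $\gamma>0$ let $\HH_\gamma$ be the Hilbert space with reproducing kernel $(1-\la z,y\ra)^{-\gamma}$, and let $\HH_0$ be the Dirichlet space, whose kernel is $\la z,y\ra^{-1}\log\frac1{1-\la z,y\ra}$. The space $\HH_1$ is the Drury--Arveson space. We fix $0\le\gamma<1$ and write
$$\delta(z)=1-|z|^2,\qquad [z,y]=|1-\la z,y\ra|,\qquad d\tau=\frac{dV}{\delta^{d+1}},\qquad \|a\|_\gamma^2=\int_\B|a|^2\delta^\gamma\,d\tau,$$
where $V$ is normalized volume. If $R=\sum z_j\partial/\partial z_j$ and $k>d/2$ is an integer, then the norm of $\HH_\gamma$ satisfies
\begin{equation}\label{norm}
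\|g\|^2\approx|g(0)|^2+\|\delta^kR^kg\|_\gamma^2 .
\end{equation}
The closure of the multiplier multiples of $f\in\HH_\gamma$ is denoted by $[f]$, and $f$ is cyclic if $[f]=\HH_\gamma$.

Brown and Shields \cite{BS} asked whether, for $d=1$ and $\gamma=0$, the cyclic functions are the outer functions whose boundary zero set has capacity zero. This holds under extra hypotheses, see e.g.\ \cite{EKR}, but Chen, Fang and Guo \cite{CFG} recently disproved it in general. Malman \cite{Mal} then showed that a cyclic and a noncyclic continuous outer function can have the same zeros. In the ball, Sampat \cite{Sam} has determined the cyclic polynomials. For more general functions one has the logarithmic criteria of Aleman, Perfekt, Richter, Sundberg and Sunkes \cite{APRSS2}: a zero-free $f$ with bounded argument is cyclic if and only if $\log f$ is a quotient of multipliers with cyclic denominator. Aleman and Richter \cite{AR} weakened the hypothesis on the argument when $d=1$. These equivalences explain the cyclicity of one function by that of another. Here we give a criterion that applies to every $f$ and involves no holomorphic function except $f$.

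Let $\beta$ be the Bergman metric, normalized by $\beta(0,z)=\log\frac{1+|z|}{1-|z|}$. Gradients, lengths of forms and Lipschitz constants always refer to $\beta$. Fix $0<\alpha\le1/2$, and for $a\ge0$ set
$$Ia(z)=I_\alpha a(z)=\int_\B\frac{\delta(z)^\alpha\,a(y)}{[z,y]^{d+1+\alpha}}\,dV(y).$$
The \emph{energy} of a locally Lipschitz function $w$ on $\B$ is
$$E(w)=\inf\{\|a\|_\gamma^2:\ |\nabla w|\le Ia\ \text{ a.e.}\}.$$
This is a Dirichlet integral in which the gradient is only required to be dominated by a potential. Some such relaxation is needed, since for $d\ge2$ even $\|\nabla z_1\|_\gamma$ is infinite. Functions in $\HH_\gamma$ have finite energy (Lemma \ref{lem:energy}). So do functions with $|\nabla w|\lesssim\delta^\alpha$, because $\delta^\alpha\approx I1_{\{|y|<1/2\}}$. These include all Euclidean Lipschitz functions.

A \emph{barrier} is a locally Lipschitz function $w:\B\to[0,1]$, $w\not\equiv0$, such that $\log w$ is plurisubharmonic.

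\begin{thm}\label{thm:cyclic}
Let $d\ge1$, $0\le\gamma<1$ and $f\in\HH_\gamma$. The following conditions are equivalent.
\begin{enumerate}
\item $f$ is cyclic in $\HH_\gamma$.
\item There are barriers $w_n$ and constants $C_n$ with $w_n\le C_n|f|$, $w_n(0)\to1$ and $E(w_n)\to0$.
\item There are barriers $w_n$, constants $C_n$ and a single $a\ge0$ with $\|a\|_\gamma<\infty$ such that $w_n\le C_n|f|$, $w_n(0)\to1$ and $|\nabla w_n|\le Ia$.
\end{enumerate}
\end{thm}

In particular, (2) and (3) do not depend on $\alpha$. If $d=1$ and the energy is omitted from (2), then the condition says that $f$ is outer. If instead plurisubharmonicity is omitted, then a condition of capacity type remains. Brown and Shields imposed two such conditions separately. The theorem says that cyclicity amounts to meeting both with the same functions.

We derive Theorem \ref{thm:cyclic} in Section \ref{sec:cyclic} from the next result, whose proof occupies Sections \ref{sec:majorant}--\ref{sec:minorant}.

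\begin{thm}\label{thm:minorant}
Let $d\ge1$ and $0\le\gamma<1$. For each $c>0$ there is $C=C(c,d,\gamma,\alpha)$ with the following property. If $w$ is a barrier with $w(0)\ge c$ and $E(w)\le1/c$, then there is $g\in\HH_\gamma$ such that
$$g(0)=1,\qquad|g|\le Cw\ \text{ in }\B,\qquad\|g-1\|^2\le C\,E(w).$$
\end{thm}

The hypothesis concerns one derivative of a real function, while the conclusion gives a holomorphic function with $(d-\gamma)/2$ derivatives in the Hardy space. For $d\ge2$ there is no outer function with prescribed modulus to start from. The usual substitute is H\"ormander's theorem \cite{Hor}; see \cite{KB} for holomorphic minorants of general plurisubharmonic functions. That method loses a negative power of $\delta$, so it is suited to spaces of Bergman type. Our work consists in removing the loss.

\begin{cor}\label{cor:zeros}
A set $Z\subseteq\B$ is contained in the zero set of a nonzero function in $\HH_\gamma$ if and only if some barrier of finite energy vanishes on $Z$.

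Moreover, if $h\not\equiv0$ is holomorphic in $\B$ and H\"older continuous of any positive order, then there is $u\in H^\infty$, $u\not\equiv0$, with $uh\in\HH_0$.
\end{cor}

For $d=1$ the second statement belongs to the classical theory that begins with \cite{Car}. We also obtain a real variable form of the iterated logarithm tests of \cite{APRSS2,AR}. For a function $U\ge1$ put $U_0=U$ and $U_{n+1}=1+\log U_n$.

\begin{cor}\label{cor:log}
Let $f\in\HH_\gamma$, and let $U\ge1$ be a plurisuperharmonic function such that $e^{-\varepsilon U}\le C_\varepsilon|f|$ for each $\varepsilon>0$. If $E(U_n)<\infty$ for some $n\ge1$, then $f$ is cyclic.
\end{cor}

For example, if $f$ is bounded and zero-free and has bounded argument, then $U=\re\,(C+\log\frac1f)^{3/2}$ satisfies the first hypothesis for large $C$. The corollaries are proved in Section \ref{sec:cor}.

Our results do not include the Drury--Arveson space. The proof needs exponents $s>\gamma$ for which $\re\,(1-\la z,y\ra)^{-s}\approx[z,y]^{-s}$, and we do not know what happens at $\gamma=1$.

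\section{The proof of Theorem \ref{thm:cyclic}}\label{sec:cyclic}

We use the following standard facts, see \cite{Rud}. The function $[z,y]^{1/2}$ satisfies the triangle inequality, $\tau$ and $\beta$ are invariant under automorphisms, holomorphic maps do not increase $\beta$, and
\begin{equation}\label{geom}
\delta(z)\le2[z,y],\qquad e^{\beta(z,y)}\approx\frac{[z,y]^2}{\delta(z)\delta(y)},\qquad|\nabla_z\la z,y\ra|\lesssim(\delta(z)[z,y])^{1/2}.
\end{equation}

The kernel of $\HH_\gamma$ is a normalized complete Pick kernel. Hence, by \cite[Theorem 1.1]{AHMR2} and \cite[Lemma 2.3]{AHMR1}, every $f$ with $\|f\|\le1$ can be written as
\begin{equation}\label{smirnov}
f=\frac{\varphi}{1-\psi},
\end{equation}
where $\varphi,\psi$ are contractive multipliers, $\psi(0)=0$, and $1-\psi$ is cyclic.

\begin{lem}\label{lem:energy}
If $g\in\HH_\gamma$, then $E(|g|)\le E(g)\lesssim\|g-g(0)\|^2$.
\end{lem}
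\begin{proof}
Let $g=\sum g_n$ be the homogeneous expansion and let $k>d/2$. The Bergman projection of $\delta^kg_n$ is $g_n/b_n$, where $b_n\approx n^k$. Thus $g-g(0)$ is the Bergman projection of $u=\delta^k\sum_{n\ge1}b_ng_n$, and $\|u\|_\gamma\approx\|g-g(0)\|$ by (\ref{norm}). Differentiating the Bergman kernel and using (\ref{geom}) gives $|\nabla g|\lesssim I_{1/2}|u|\lesssim I_\alpha|u|$.
\end{proof}

\begin{lem}\label{lem:dom}
Suppose that $0\le u_n\le I_\alpha a$, $\|a\|_\gamma<\infty$, and $u_n\to0$ locally uniformly. Then $u_n\le I_{\alpha/2}a_n$ for functions $a_n$ with $\|a_n\|_\gamma\to0$.
\end{lem}
\begin{proof}
Write $a=a'+a''$, where $a'$ has compact support and $\|a''\|_\gamma<\varepsilon$. Then $u_n\le\min(u_n,C_\varepsilon\delta^\alpha)+CI_{\alpha/2}a''$. For large $n$ the minimum is at most $\varepsilon\delta^{\alpha/2}\lesssim\varepsilon I_{\alpha/2}1_{\{|y|<1/2\}}$.
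\end{proof}

The next lemma is a variant of a division theorem from \cite{APRSS1}.

\begin{lem}\label{lem:div}
Let $k>d/2$, and let $u,\varphi\in\HH_\gamma\cap H^\infty$, where $\varphi$ is zero-free and $u/\varphi$ is bounded. Then $u^{k+1}/\varphi\in\HH_\gamma$. Also, $\|u^{k+1}\|\lesssim\|u\|_\infty^k\|u\|$.
\end{lem}
\begin{proof}
Let $1\le j\le k$ and $n=2k/j$. Since $jn>d$, the independence of Besov norms of the order of differentiation (see \cite{ZZ}) gives
$$\int|\delta^jR^ju|^n\delta^\gamma d\tau\approx\int|\delta^kR^ku|^n\delta^\gamma d\tau\lesssim\|u\|_\infty^{n-2}\|u\|^2,$$
and likewise for $\varphi$. Each term in the expansion of $R^k(u^{k+1}/\varphi)$ is a product of derivatives of $u$ and $\varphi$ of total order $k$, multiplied by a bounded function $u^i/\varphi^{i'}$ with $i\ge i'$. H\"older's inequality gives the first assertion, and with $\varphi=1$ it gives the second.
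\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Suppose $f$ is cyclic. Choose multiplier multiples $f_n$ of $f$ with $\|f_n\|=1$ and $f_n\to1$, and write $f_n=\varphi_n/(1-\psi_n)$ as in (\ref{smirnov}). Then $\|\varphi_n\|\le1$ and $\varphi_n(0)\to1$, so $\|\varphi_n-1\|\to0$. By Lemma \ref{lem:energy} the barriers $w_n=|\varphi_n|\le2|f_n|$ satisfy (2).

If (2) holds, then along a subsequence $|\nabla w_n|\le Ia_n$ with $\sum\|a_n\|_\gamma<\infty$. Thus (3) holds with $a=\sum a_n$.

Under (3) the $w_n$ are locally equicontinuous, so $w_n\to1$ locally uniformly by the maximum principle. In particular, each of (2) and (3) implies that $f$ is zero-free.

Next we show $(2)\Rightarrow(1)$. Theorem \ref{thm:minorant} gives $g_n\to1$ in $\HH_\gamma$ with $|g_n|\le Cw_n\le C$. Normalize $f$, write it as in (\ref{smirnov}), and put $u_n=(1-\psi)g_n$. Then $u_n/\varphi$ is bounded. By Lemma \ref{lem:div} the functions $u_n^{k+1}$ lie in $\varphi\HH_\gamma\subseteq[\varphi]\subseteq[f]$ and are bounded in norm. They converge weakly to the cyclic multiplier $(1-\psi)^{k+1}$, so $f$ is cyclic.

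Finally assume (3). For small $t>0$ choose $n$ such that $w_n>e^{-t}$ on $\{\delta=t\}$. Define $w^t=\max(w_ne^{-\delta},e^{-2t})$ on $\{\delta>t\}$, and $w^t=w_ne^{-\delta}$ elsewhere. The two expressions agree near $\{\delta=t\}$, so $w^t$ is a barrier. It is bounded by a multiple of $|f|$, it equals $e^{-2t}$ on $\{\delta\ge2t\}$, and $|\nabla w^t|\le Ia+C\delta^\alpha$. Let $t\to0$. By Lemma \ref{lem:dom}, condition (2) holds with $\alpha/2$ in place of $\alpha$. Since $\alpha$ was arbitrary in the previous paragraph, $f$ is cyclic.
\end{proof}

\section{The proofs of Corollaries \ref{cor:zeros} and \ref{cor:log}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
A fixed automorphism of $\B$ preserves $\HH_\gamma$ and changes $\delta$ and $[z,y]$ by bounded factors, so it preserves finiteness of the energy. Hence Theorem \ref{thm:minorant} shows that every barrier of finite energy majorizes a nonzero function in $\HH_\gamma$. Conversely, if $f\not\equiv0$ vanishes on $Z$ and $\|f\|\le1$, then $|\varphi|$ from (\ref{smirnov}) is a barrier of finite energy that vanishes on $Z$.

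If $h$ is H\"older continuous, then $|\nabla h|\lesssim\delta^\alpha$ for some $\alpha>0$. So $|h|/\|h\|_\infty$ is a barrier of finite energy for $\gamma=0$, and it majorizes some $g\in\HH_0\setminus\{0\}$. Take $u=g/h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
Each $U_i$ is plurisuperharmonic. Hence, for $\varepsilon_i>0$, the function $w=\exp(-\sum_{i<n}\varepsilon_iU_i)$ is a barrier bounded by a multiple of $|f|$. We have $\nabla U_i=U_i\cdots U_{n-1}\nabla U_n$ and $xe^{-\varepsilon x}\le1/\varepsilon$. Therefore
$$|\nabla w|\le\sum_{i<n}\frac{\min(1,\varepsilon_iU_i)}{\varepsilon_{i+1}\cdots\varepsilon_{n-1}}\,|\nabla U_n|.$$
Choose $\varepsilon_{n-1},\dots,\varepsilon_0$ small, in this order, and apply Lemma \ref{lem:dom} to each term. We obtain condition (2) of Theorem \ref{thm:cyclic} with $\alpha/2$ in place of $\alpha$.
\end{proof}

\section{A majorant for the gradient}\label{sec:majorant}

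Unless we say otherwise, constants now depend only on $d,\gamma,\alpha$. Fix
$$\gamma<s_1<s_2<s_3<1,\qquad\theta=\tfrac14\min(\alpha,s_3-s_2).$$
Let $B(z)$ be the $\beta$-ball of radius $1$ about $z$. A positive function is \emph{moderate} if its logarithm is Lipschitz, with a constant of the kind just described. By (\ref{geom}), $\delta$ and $[\,\cdot\,,y]$ are moderate.

We write $x\preceq z$ if $x=tz$ with $0\le t\le1$. In that case $e^{\beta(x,z)}\approx\delta(x)/\delta(z)$, and $\int_x^z$ denotes integration over the segment with respect to $\beta$-length. For $F\ge0$ put
$$F^*(z)=\sup_{x\preceq z}F(x)e^{-\theta\beta(x,z)}.$$
If $F$ is moderate, then so is $F^*$, because the maps $z\mapsto tz$ are $1$-Lipschitz. Also put
$$K_{l,s}(z,y)=\frac{\delta(z)^l\delta(y)^s}{[z,y]^{l+s}},\qquad K_{l,s}F(z)=\int K_{l,s}(z,y)F(y)\,d\tau(y).$$
Thus $I=K_{\alpha,d+1}$. By \cite[1.4.10]{Rud},
\begin{equation}\label{FR}
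K_{l,s}1\lesssim1\qquad(l>0,\ s>d),
\end{equation}
and so Fubini's theorem gives
\begin{equation}\label{L2}
\|(K_{d+1,s}F^2)^{1/2}\|_\gamma\lesssim\|F\|_\gamma\qquad(s>\gamma).
\end{equation}

Given $z$ and $j\ge0$, let $Q_j=\{y:2^{j-1}\delta(z)\le[z,y]<2^j\delta(z)\}$, and let $z^j\preceq z$ satisfy $\delta(z^j)=\min(1,2^j\delta(z))$. On $Q_j$ we have $[z,y]\approx[z^j,y]\approx\delta(z^j)$. Hence, for $l>\theta$ and any $l'$,
\begin{equation}\label{dyadic}
K_{l,s}F(z)\lesssim\sum_{j\ge0}2^{-jl}K_{l',s}(F1_{Q_j})(z^j)\lesssim(K_{l',s}F)^*(z).
\end{equation}
We also need the standard estimate
\begin{equation}\label{two}
K_{l,s'}K_{d+1,s}F\lesssim K_{d+1,s}F\qquad(l>d+1,\ 0<s<s').
\end{equation}
To verify it, consider $\int K_{l,s'}(z,y)K_{d+1,s}(y,x)\,d\tau(y)$. The part where $[y,x]\ge[z,x]/4$ is $\lesssim K_{d+1,s}(z,x)$ by (\ref{FR}). On the remaining part $[z,y]\ge[z,x]/4$, and the density with respect to $dV$ is
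$$\lesssim\delta(z)^{d+1}\delta(x)^s[z,x]^{-d-1-s'}[y,x]^{s'-s-d-1}.$$
Since $V\{y:[y,x]<t\}\lesssim t^{d+1}$, this part has the same bound.

\begin{lem}\label{lem:majorant}
Let $w_0$ be a barrier with $|\nabla w_0|\le Ia_0$ and $0<\|a_0\|_\gamma<\infty$. Then there are a barrier $w\le w_0$ with $w(0)\ge e^{-\|a_0\|_\gamma^2}w_0(0)$ and a moderate function $a$ such that
$$|\nabla w|\le a^*,\qquad a\lesssim1,\qquad\|a\|_\gamma\lesssim\|a_0\|_\gamma,$$
and $K_{l,s}a^2\lesssim a^2$ for each fixed $l>d+1$ and $s>s_2$.
\end{lem}
\begin{proof}
Set $a_1=(K_{d+1,s_1}a_0^2)^{1/2}$. The Cauchy--Schwarz inequality and (\ref{FR}) give $K_{d+1,d+1}a_0\lesssim a_1$, so $Ia_0\lesssim a_1^*$ by (\ref{dyadic}). Let
$$v(z)=\re\int\Big(\frac{\delta(y)}{1-\la z,y\ra}\Big)^{s_1}a_0(y)^2\,d\tau(y)\approx K_{0,s_1}a_0^2(z),\qquad w=w_0e^{-v}.$$
The function $v$ is positive and pluriharmonic, so $w$ is a barrier. We have $v(0)\le\|a_0\|_\gamma^2$ and $a_1^2\lesssim v$. The triangle inequality shows that
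\begin{equation}\label{vmon}
v(x)\lesssim v(z)\quad\text{whenever }[x,z]\lesssim\delta(x),
\end{equation}
in particular when $x\preceq z$. By (\ref{geom}) and (\ref{dyadic}), $|\nabla v|\lesssim K_{1/2,s_1}a_0^2\lesssim(a_1^2)^*$. Consequently, for some $\varepsilon_1>0$,
$$|\nabla w|\lesssim e^{-v}(a_1+a_1^2)^*\lesssim(a_1e^{-\varepsilon_1v})^*.$$

Define $a^2=CK_{d+1,s_2}(a_1^2e^{-\varepsilon_2v})$. Since $a_1$ and $v$ are moderate, integration over $B(z)$ shows that $|\nabla w|\le a^*$ if $\varepsilon_2$ is small and $C$ is large. By (\ref{dyadic}), (\ref{vmon}) and (\ref{two}) there is $\varepsilon_3>0$ with
$$a(z)^2\lesssim\sum_j2^{-j}e^{-\varepsilon_3v(z^j)}K_{d+2,s_2}a_1^2(z^j)\lesssim\sum_j2^{-j}e^{-\varepsilon_3v(z^j)}v(z^j)\lesssim1.$$
The last two assertions follow from (\ref{L2}) and (\ref{two}).
\end{proof}

\section{A uniform estimate for $\db$}

The following form of H\"ormander's theorem is essentially known. The twisting argument comes from Berndtsson and Charpentier \cite{BC}; compare also \cite{Del}.

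\begin{lem}\label{lem:dbar}
There is $N_0=N_0(d)$ such that the following holds for $N\ge N_0$. Let $\phi\not\equiv-\infty$ be plurisubharmonic in $\B$, and let $\omega$ be a $\db$-closed $(0,1)$-form with
$$\int_{B(z)}|\omega|^2e^{-2\phi}d\tau\le\delta(z)^{-2N},\qquad z\in\B.$$
Then there is $h$ with $\db h=\omega$ and $\int_{B(z)}|h|^2e^{-2\phi}d\tau\le C(N,d)\delta(z)^{-2N}$ for all $z$.
\end{lem}
\begin{proof}
By regularization and weak limits it suffices to prove a uniform estimate on a smaller concentric ball $\Omega$, with $\phi$ smooth on $\overline\Omega$. Define $\Phi$ by $e^{-\Phi}dV=e^{-2\phi}\delta^{2N}d\tau$, and let $h$ be the solution of least norm in $L^2(\Omega,e^{-\Phi}dV)$.

Fix $z$, and let $\psi$ be the composition of $(d+1)\log(1/\delta)$ with an automorphism that takes $z$ to $0$. Then $|\db\psi|\le C(d)$, $\int e^{-\psi}d\tau=1$, and
$$i\partial\db(\Phi-\psi)\ge(2N-2d-2)\,i\partial\db\log(1/\delta).$$
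The function $he^{-\psi}$ is orthogonal to the holomorphic functions in $L^2(\Omega,e^{\psi-\Phi}dV)$. H\"ormander's estimate \cite{Hor} bounds its norm by that of $\db(he^{-\psi})$, measured in the metric $i\partial\db(\Phi-\psi)$. Thus
$$\int_\Omega|h|^2e^{-\psi-\Phi}dV\le\frac{C(d)}N\int_\Omega(|\omega|^2+|h|^2)e^{-\psi-\Phi}dV.$$
For large $N$ the last term can be absorbed. By the hypothesis and Fubini's theorem, $\int|\omega|^2e^{-\psi-\Phi}dV\le C(N,d)\int e^{-\psi}d\tau$. Since $\psi\le C(d)$ on $B(z)$, the lemma follows.
\end{proof}

\section{A weight that grows along radii}

Let $w$ and $a$ be as in Lemma \ref{lem:majorant}. For a parameter $0<\eta\le\theta/2$ put
$$A=a^*,\qquad W=A+w,\qquad\sigma=A+\eta w,\qquad r=A/W,\qquad q=A/\sigma .$$
Then $r\le q\le1$, and
\begin{equation}\label{rq}
r\ge\eta\ \Longrightarrow\ q\ge1/2 .
\end{equation}
Where $r$ is small, $w$ is nearly constant on large balls. Since $|\nabla w|\le A$, the logarithms of $a,A,W,\sigma,r,q$ have a common Lipschitz constant $c_0\ge1$. \emph{This constant, and all implied constants in this section, are independent of $\eta$.} Choose integers
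$$k>2c_0+d+1,\qquad p\ge c_0/\theta,\qquad N\ge\max(pc_0,N_0,d),$$
and put $\kappa=8N/\theta$ and $M=\kappa+p+1$. Since $a$ is bounded and $a(x)e^{-c_0\beta(x,z)}\le a(z)$, we have
\begin{equation}\label{Ap}
A^p\lesssim a .
\end{equation}
Let a prime denote the outward derivative along a radius with respect to $\beta$-length. By the definition of $a^*$ we have $-\theta A\le A'\le c_0A$, and $A'=-\theta A$ where $A>a$. Hence
\begin{equation}\label{sigma}
-2\theta\le(\log\sigma)'\le-\tfrac\theta2q+(c_0+1)\,q\,1_{\{A=a\}} .
\end{equation}
The next lemma compensates for the last term by a pluriharmonic function.

\begin{lem}\label{lem:G}
There is a holomorphic function $G$ with $\re G\ge0$, $|G(0)|\lesssim1$ and
\begin{equation}\label{Gder}
\delta^j|R^jG|\lesssim(1+\re G)(a/\sigma)^{j/k},\qquad1\le j\le k,
\end{equation}
such that $\Psi=\sigma^{-\kappa}e^{\re G}$ is moderate and
\begin{equation}\label{growth}
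\Psi(z)\gtrsim\Psi(x)\exp\Big(4N\int_x^zq\Big),\qquad x\preceq z .
\end{equation}
\end{lem}
\begin{proof}
Let $Y=\{a\ge e^{-2c_0}A\}$ and $J_l=K_{l,s_3}(q1_Y)$. Given $z$ and $y$, choose $x\preceq y$ with $\delta(x)=\min(1,2[z,y])$. Then $e^{\beta(z,x)}\lesssim[z,y]/\delta(z)$. Going from $z$ to $x$, and then radially to $y$, we find
$$A(y)\sigma(y)\gtrsim A(z)\sigma(z)K_{2c_0,3\theta}(z,y).$$
On $Y$ we have $q\lesssim a^2/(A\sigma)$. Thus Lemma \ref{lem:majorant} gives
$$J_k\lesssim\frac{K_{k-2c_0,\,s_3-3\theta}\,a^2}{A\sigma}\lesssim\frac a\sigma\le1 .$$
By (\ref{dyadic}), $J_{1/2}$ and $J_1$ are bounded as well. Also $J_0(0)=J_k(0)\lesssim1$. For a constant $L$ to be chosen, set
$$G(z)=L\int_Yq(y)b_y(z)\,d\tau(y),\qquad b_y(z)=\Big(\frac{\delta(y)}{1-\la z,y\ra}\Big)^{s_3}.$$
Then $\re G\approx LJ_0$, $|\nabla G|\lesssim LJ_{1/2}$, and $\delta^j|R^jG|\lesssim LJ_j\le LJ_0^{1-j/k}J_k^{j/k}$. It remains to choose $L$ so that (\ref{growth}) holds.

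Let $x\preceq z$. Let $Y'$ be the union of the balls $B(x')$, where $x\preceq x'\preceq z$ and $A(x')=a(x')$. Then $Y'\subseteq Y$. For $y\in Y'$ we have $\re b_y(z)\gtrsim1$ and $[x,y]\le C_1\delta(x)$, with a constant $C_1\ge2$. For arbitrary $y$,
$$|b_y(x)|\lesssim K_{1,s_3}(x,y)\ \text{ if }[x,y]\le C_1\delta(x),\qquad|b_y(z)-b_y(x)|\lesssim K_{1,s_3}(x,y)\ \text{ otherwise}.$$
The second bound holds because $|z-x|\le\delta(x)$. Since $\re b_y\ge0$, it follows that
$$\re G(z)-\re G(x)+CLJ_1(x)\gtrsim L\int_{Y'}q\,d\tau\gtrsim L\int_x^zq\,1_{\{A=a\}} .$$
For large $L$ this and (\ref{sigma}) give (\ref{growth}), because $\kappa\theta/2=4N$.
\end{proof}

We fix a small constant $r_0\in(0,1/2)$ as follows, and from now on require $\eta\le r_0$. Where $r\le r_0$ we have $r\le q(r+\eta)\le2r_0q$, while always $|(\log W)'|\le(c_0+1)r$. So, if $2M(c_0+1)r_0\le1$, then (\ref{growth}) gives
\begin{equation}\label{slow}
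(W^j\Psi)(x)\lesssim(W^j\Psi)(z)\exp\Big(-2\int_x^zq\Big),\qquad0\le j\le M,
\end{equation}
whenever $x\preceq z$ and $r\le r_0$ on the segment between them.

Next, suppose $x\preceq z$, $r(x)\le1/2$ and $w(z)\le w(x)/2$. Then $W(x)/4\le w(x)-w(z)\le A(x)e^{c_0\beta(x,z)}$, so
\begin{equation}\label{cut}
1\lesssim r(x)\,(\delta(x)/\delta(z))^{c_0}.
\end{equation}
If $x=e^{-\rho}z$ with $0<\rho\le1$, then $\delta(x)\approx\delta(z)+\rho$. We take $r_0$ so small that (\ref{cut}) and $r(x)\le r_0$ then force $\delta(z)<\rho$.

\section{The proof of Theorem \ref{thm:minorant}}\label{sec:minorant}

We start from a H\"ormander solution and improve it one scale at a time. At each scale we smooth the function where $w$ is nearly constant, cut it off where $w$ drops at a finer scale, and restore holomorphy by Lemma \ref{lem:dbar}. Elsewhere the function is allowed to grow, and (\ref{growth}) pays for this. The alternation of smoothing and solving is in the spirit of the Nash--Moser method.

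Let $0<\rho_0\le1$ and $\lambda\ge200$. For $t=0,1,\dots$ put
$$\rho_t=\rho_0\lambda^{-t},\qquad z_t=e^{-\rho_t}z,\qquad\mu_t=\Big(\frac{(\delta+\rho_t)^2}{\delta\rho_t}\Big)^N .$$
Until the end of the proof of Lemma \ref{lem:induction}, implied constants are independent of $\eta$, $\lambda$, $\rho_0$ and $t$. Constants $C_\lambda$ may in addition depend on $\lambda$. We write
$$\Theta=W^M\Psi,\qquad F^\sharp(z)=\sup_{B(z)}|F|,\qquad\loc F(z)=\Big(\int_{B(z)}|F|^2w^{-2M}d\tau\Big)^{1/2}.$$
If $F$ is holomorphic in $B(z)$, then $|F(z)|\lesssim W(z)^M\loc F(z)$.

Let $c_1$ be a Lipschitz constant for the logarithm of $\Gamma=\Psi r^p$, and fix an integer $m\ge2N+3c_1+1$. The smoothing operators are
$$P_tF(z)=\sum_{j<m}\frac{\rho_t^j}{j!}(R^jF)(z_t).$$
Thus $P_tF(z)$ is the value at $s=0$ of the Taylor polynomial of $s\mapsto F(e^{-s}z)$ about $\rho_t$. The $P_t$ commute with $R$ and fix the constants.

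\begin{lem}\label{lem:P}
If $F$ is holomorphic in $\B$, $t\le T$ and $0\le j\le k$, then
$$|R^jP_T\cdots P_tF(z)|\lesssim\delta(z_t)^{-j}F^\sharp(z_t).$$
\end{lem}
\begin{proof}
Write $|u|_\varrho=\sup_{|s|\le\varrho}|u(e^{-s}z)|$. By the Schwarz lemma $e^{-s}z_t\in B(z_t)$ for $|s|\le\delta(z_t)/8$, and $\delta(z_t)\ge\rho_t/2$. So Cauchy's estimates give $|R^jP_tF|_{\rho_t/32}\lesssim\delta(z_t)^{-j}F^\sharp(z_t)$. For $\varrho_i\ge\rho_i$ they also give
$$|P_iu|_\varrho\le(1+C\rho_i/\varrho_i)\,|u|_{\varrho+2\varrho_i}.$$
Apply this for $t<i\le T$ with $\varrho_i=100^{t-i}\rho_t$, and note that $\sum2\varrho_i<\rho_t/32$ and $\sum\rho_i/\varrho_i\le1$.
\end{proof}

We will construct holomorphic functions $H_t$ that satisfy, for a number $X>0$,
\begin{equation}\tag{$\mathrm I_t$}
\loc{H_t}(z)\le X\,\Psi(z_t)\,\mu_t(z),\qquad z\in\B .
\end{equation}
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Given $H_t$, define
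$$\vartheta_t(z)=1-\chi\Big(\frac{r(z_t)}{2r_0}\Big),\qquad\chi_t(z)=\chi\Big(\frac{w(z)}{w(z_t)}\Big),\qquad F_t=(1-\vartheta_t)H_t+\vartheta_t\chi_tP_tH_t .$$
The function $\chi_t$ is only used on the support of $\vartheta_t$, where $r(z_t)\le r_0$ and hence $w(z_t)\ge W(z_t)/2>0$.

\begin{lem}\label{lem:step}
Assume $(\mathrm I_t)$ and write $\rho=\rho_t$, $\delta=\delta(z)$. There is a function $h_t$ such that $H_{t+1}=F_t-h_t$ is holomorphic and
\begin{align}
\loc{h_t}(z)&\lesssim X\,\Gamma(z_t)\Big(\frac\rho\delta\Big)^N\frac\rho{\delta+\rho},\label{h}\\
\loc{H_{t+1}}(z)&\lesssim X\,\Psi(z_t)\mu_t(z),\label{crude}\\
\loc{H_{t+1}-H_t}(z)&\lesssim X\,\Psi(z)(\rho/\delta)^{N+1}\qquad\text{if }\delta\ge\rho .\label{increment}
\end{align}
\end{lem}
\begin{proof}
By $(\mathrm I_t)$ and Lemma \ref{lem:P},
\begin{equation}\label{PH}
|P_tH_t(z)|\lesssim H_t^\sharp(z_t)\lesssim X\Theta(z_t)(1+\delta/\rho)^N .
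\end{equation}
On the support of $\vartheta_t\chi_t$ we have $w(z)\ge W(z_t)/8$. Hence $\loc{F_t}(z)\lesssim X\Psi(z_t)\mu_t(z)$. Next,
$$\db F_t=(\chi_tP_tH_t-H_t)\,\db\vartheta_t+\vartheta_t\,(P_tH_t)\,\db\chi_t .$$
Here $|\db\vartheta_t|\lesssim r(z_t)^p$, because $\db\vartheta_t$ is bounded and vanishes unless $r(z_t)\ge r_0/2$.

First suppose $\delta<\rho$. Where $\vartheta_t\db\chi_t\ne0$, inequality (\ref{cut}) holds with $x=z_t$. Since $N\ge pc_0$, at such points
$$|\db\chi_t|\lesssim\frac{A(z)+A(z_t)}{w(z_t)}\lesssim r(z_t)(\rho/\delta)^{c_0}\lesssim r(z_t)^p(\rho/\delta)^N .$$
Together with (\ref{PH}) this shows that
$$|\db F_t|w^{-M}\lesssim r(z_t)^p|H_t|w^{-M}+X\Gamma(z_t)(\rho/\delta)^N .$$

Now suppose $\delta\ge\rho$. By the choice of $r_0$, we have $\chi_t=1$ on the support of $\vartheta_t$. Taylor's formula, Cauchy's estimates and $(\mathrm I_t)$ give $|H_t-P_tH_t|(z)\lesssim X\Theta(z)(\rho/\delta)^{m-N}$. Since $\beta(z,z_t)\lesssim1$, we obtain
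\begin{equation}\label{coarse}
|\db F_t|w^{-M}\lesssim X\Gamma(z_t)(\rho/\delta)^{m-N},\qquad|F_t-H_t|w^{-M}\lesssim X\Psi(z)(\rho/\delta)^{m-N}.
\end{equation}
The two cases and $(\mathrm I_t)$ imply that for all $z$
\begin{equation}\label{data}
\loc{\db F_t}(z)\lesssim X\Gamma(z_t)\Big(\frac\rho\delta\Big)^N\Big(\frac\rho{\delta+\rho}\Big)^{3c_1+1}.
\end{equation}

To apply Lemma \ref{lem:dbar} we replace $\Gamma$ by
$$\Lambda(z)=\max_{|y|=e^{-\rho}}\Gamma(y)\Big(\frac\rho{[z,y]}\Big)^{2c_1+1},$$
which is moderate and has a plurisubharmonic logarithm. For $|y|=e^{-\rho}$ we have $e^{\beta(z_t,y)}\lesssim([z,y]/\rho)^2$ and $[z,y]\gtrsim\delta+\rho$. If also $z_t\preceq y$, then $[z,y]\approx\delta+\rho$ and $e^{\beta(z_t,y)}\approx(\delta+\rho)/\rho$. Therefore
$$\Gamma(z_t)\Big(\frac\rho{\delta+\rho}\Big)^{3c_1+1}\lesssim\Lambda(z)\lesssim\Gamma(z_t)\frac\rho{\delta+\rho}.$$
By (\ref{data}), Lemma \ref{lem:dbar} with $\phi=M\log w+\log\Lambda$ gives a solution of $\db h_t=\db F_t$ that satisfies (\ref{h}). Then (\ref{crude}) follows from the bound for $\loc{F_t}$. If $B(z)\subseteq\{\delta\ge\rho\}$, then (\ref{increment}) follows from (\ref{h}) and (\ref{coarse}). In the remaining case $\delta\approx\rho$, and it follows from (\ref{crude}) and $(\mathrm I_t)$.
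\end{proof}

Estimate (\ref{crude}) loses a constant at each step. Where $r$ stays small there is no growth of $\Psi$ to absorb this, so we treat many steps at once. Put $D_i=H_{i+1}-P_iH_i$. These functions are holomorphic, and for $b\le t$
$$P_tH_t=P_t\cdots P_bH_b+\sum_{i=b}^{t-1}P_t\cdots P_{i+1}D_i .$$
We have $\beta(z_i,z_{i+1})\le\log\lambda+C$. By this and (\ref{cut}) there is $r_1=r_1(\lambda)\in(0,r_0/2)$ such that $r(z_i)\le r_1$ has two consequences: $r\le r_0$ between $z_i$ and $z_{i+1}$, and $\vartheta_i=\chi_i=1$ within distance $2$ of $z_{i+1}$. On that ball $D_i=-h_i$, so (\ref{h}) gives
$$D_i^\sharp(z_{i+1})\le C_\lambda X\,(\Theta r^p)(z_i)\,\rho_i/\delta(z_i).$$
Thus, if $(\mathrm I_i)$ holds and $r(z_i)\le r_1$ for $b\le i<t$, then Lemma \ref{lem:P} yields, for $0\le j\le k$,
\begin{equation}\label{unroll}
|R^jP_tH_t(z)|\lesssim\frac{H_b^\sharp(z_b)}{\delta(z_b)^j}+C_\lambda X\sum_{i=b}^{t-1}\frac{(\Theta r^p)(z_i)}{\delta(z_i)^j}\,\frac{\rho_i}{\delta(z_i)} .
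\end{equation}
For $j\ge1$ we may replace $H_b$ by $H_b-1$ on the right.

\begin{lem}\label{lem:induction}
There are $\lambda$ and $\eta$, depending only on $d,\gamma,\alpha$, with the following property. If $(\mathrm I_0)$ holds with $X/\lambda$ in place of $X$, then the functions given by Lemma \ref{lem:step} satisfy $(\mathrm I_t)$ for all $t$.
\end{lem}
\begin{proof}
Assume $(\mathrm I_i)$ for $i\le t$ and fix $z$. Note that
\begin{equation}\label{mu}
\mu_t(z)/\mu_{t+1}(z)\approx\lambda^{-N}e^{2N\beta(z_t,z_{t+1})}\lesssim\lambda^N .
\end{equation}

Suppose first that $\delta(z)\ge\rho_t$, or that $q\ge1/2$ between $z_t$ and $z_{t+1}$. In either case (\ref{growth}) gives $\Psi(z_{t+1})\gtrsim\Psi(z_t)e^{2N\beta(z_t,z_{t+1})}$. By (\ref{crude}) and (\ref{mu}),
\begin{equation}\label{case1}
\loc{H_{t+1}}(z)\lesssim\lambda^{-N}X\Psi(z_{t+1})\mu_{t+1}(z).
\end{equation}

Otherwise $\delta(z)<\rho_t$, and by (\ref{rq}) we have $r<\eta$ somewhere between $z_t$ and $z_{t+1}$. Then $r(y_t)\le\eta':=C_\lambda\eta$ for all $y\in B(z)$, where $C_\lambda\ge1$. We require $\eta'\le r_1$. Then $\vartheta_t=1$ on $B(z)$.

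Fix $y\in B(z)$, and let $b$ be the least index such that $r(y_i)\le r_1$ for $b\le i\le t$. We have $\delta(y_b)\approx\rho_b$. If $b=0$, the hypothesis gives $H_0^\sharp(y_0)\lesssim\lambda^{-1}X\Theta(y_0)$. If $b>0$, then $r(y_{b-1})>r_1$, so $r(y_b)\ge1/C_\lambda$ and $H_b^\sharp(y_b)\le C_\lambda X(\Theta r^p)(y_b)$. Put $e_i=\int_{y_i}^{y_t}q$. By (\ref{unroll}), (\ref{slow}) and $p\ge2$,
$$|P_tH_t(y)|\lesssim X\Theta(y_t)\Big(\frac1\lambda+C_\lambda\sum_{i=b}^t\big(r(y_i)e^{-e_i}\big)^2\Big).$$
For $i<t$ we have $\beta(y_i,y_{i+1})\gtrsim1$, so $r(y_i)\le q(y_i)\lesssim e_i-e_{i+1}$. Hence
$$\sum_ir(y_i)e^{-e_i}\lesssim1+\int_0^\infty e^{-x}dx .$$
Moreover, each term of this sum is at most $(\eta')^{1/(2c_0)}$. This is clear if $r(y_i)\le\eta'$. If $r(y_i)>\eta'$, then $r\ge\eta'\ge\eta$ on an initial part of the segment from $y_i$ to $y_t$ of length $c_0^{-1}\log(r(y_i)/\eta')$. In that case (\ref{rq}) gives $e^{-e_i}\le(\eta'/r(y_i))^{1/(2c_0)}$, as required. We conclude that
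$$\loc{F_t}(z)\lesssim X\Psi(z_t)\big(\lambda^{-1}+C_\lambda\eta^{1/(2c_0)}\big).$$
Also $\loc{h_t}(z)\lesssim\eta'X\Psi(z_t)\mu_t(z)$ by (\ref{h}). Using $\Psi(z_t)\lesssim\Psi(z_{t+1})$, (\ref{mu}) and $\mu_{t+1}\ge1$, we obtain
\begin{equation}\label{case2}
\loc{H_{t+1}}(z)\lesssim\big(\lambda^{-1}+C_\lambda\eta^{1/(2c_0)}\big)X\Psi(z_{t+1})\mu_{t+1}(z).
\end{equation}
Choose first $\lambda$ large and then $\eta$ small. Then (\ref{case1}) and (\ref{case2}) give $(\mathrm I_{t+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minorant}]
A barrier of energy $0$ is constant, and then $g=1$ will do. Otherwise, Lemma \ref{lem:majorant} reduces us, with a smaller $c$, to the functions $w$ and $a$ studied above. We must find $g$ with $g(0)=1$, $|g|\lesssim w$ and $\|g-1\|\lesssim\|a\|_\gamma$. Fix $\lambda$ and $\eta$ as in Lemma \ref{lem:induction}, and let constants now depend on $c$ as well. Then $\sigma\approx W\lesssim1$, $\Psi\gtrsim1$ and $\Psi(0)\lesssim1$.

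We begin with $H_0$. Let $F=\chi(w/w(0))$. Both $1-F$ and $\db F$ vanish outside $\{w\le w(0)/2\}$. On this set $1\lesssim A(0)\delta^{-c_0}$ and $|z|\gtrsim1$. Hence
$$|1-F|+|\db F|\,w^{-M}|z|^{-d}\lesssim A(0)^p\delta^{-N}.$$
Solve $\db h=\db F$ by Lemma \ref{lem:dbar} with $\phi=M\log w+d\log|z|$. Then $h$ is holomorphic near $0$, and $h(0)=0$ because $|z|^{-2d}$ is not integrable there. So $H_0=F-h$ is holomorphic and
\begin{equation}\label{H0}
H_0(0)=1,\qquad\loc{H_0}\lesssim\delta^{-N},\qquad(H_0-1)^\sharp\lesssim A(0)^p\delta^{-N}.
\end{equation}
Thus Lemma \ref{lem:induction} applies with $X=C\rho_0^{-N}$, where $C$ is independent of $\rho_0$. By (\ref{increment}), the $H_t$ converge locally uniformly to a holomorphic function $H$, and $|H(0)-1|\lesssim X\rho_0^{N+1}\lesssim\rho_0$. We fix $\rho_0$ so that $|H(0)|\ge1/2$. From now on $\rho_0$ and $X$ are constants. Summing (\ref{increment}) from the first index $i$ with $\rho_i\le\delta(z)$ gives
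\begin{equation}\label{size}
\loc{H_t}(z)\lesssim\Psi(z)\quad\text{if }\delta(z)\gtrsim\rho_t,\qquad\text{and}\qquad\loc H\lesssim\Psi .
\end{equation}

Put $\Xi=W^{M-p}\Psi\approx We^{\re G}$. By (\ref{Ap}) we have $\Theta r^p=\Xi A^p\lesssim\Xi a$. We claim that
\begin{equation}\label{Hder}
\delta^j|R^jH|\lesssim\Xi\,a^{j/k},\qquad0\le j\le k .
\end{equation}
By (\ref{size}) and Cauchy's estimates the left side is $\lesssim\Theta$. This proves the claim for $j=0$, and also at points where $r\ge r_1$.

Suppose $j\ge1$ and $r(z)<r_1$. Let $b$ be the least index such that $r(z_i)\le r_1$ for all $i\ge b$. If $b>0$, then $r(z_b)\gtrsim1$, and (\ref{size}) gives $H_b^\sharp(z_b)\lesssim(\Xi a)(z_b)$. If $b=0$, then (\ref{H0}) gives $(H_0-1)^\sharp(z_0)\lesssim A(0)^p\lesssim(\Xi a)(z_0)$, because $z_0$ lies in a fixed compact set. For $i\ge b$ we have $\Xi(z_i)\lesssim\Xi(z)$ by (\ref{slow}). Since $k>2c_0$, we also have
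$$a(z_i)\lesssim a(z_i)^{j/k}\lesssim a(z)^{j/k}\big(\delta(z_i)/\delta(z)\big)^{j/2}.$$
Now $P_tH_t\to H$ locally uniformly, so (\ref{unroll}) yields
$$\delta(z)^j|R^jH(z)|\lesssim\Xi(z)\,a(z)^{j/k}\Big(1+\sum_{i\ge0}\Big(\frac{\delta(z)}{\delta(z)+\rho_i}\Big)^{1/2}\frac{\rho_i}{\delta(z)+\rho_i}\Big).$$
The sum is bounded, and (\ref{Hder}) follows.

Let $g$ be the constant multiple of $He^{-2G}$ with $g(0)=1$. The constant is bounded, since $|H(0)|\ge1/2$ and $|G(0)|\lesssim1$. By (\ref{Gder}) and the chain rule, for $0\le j\le k$,
$$\delta^j|R^je^{-2G}|\lesssim(1+\re G)^je^{-2\re G}(a/W)^{j/k}\lesssim W^{-1}e^{-\re G}a^{j/k}.$$
With (\ref{Hder}) and Leibniz's rule we get $\delta^k|R^kg|\lesssim a$. Hence $\|g-1\|\lesssim\|a\|_\gamma$ by (\ref{norm}).

Finally, the mean value inequality on the $\beta$-ball of radius $\varepsilon\le1$ about $z$, together with (\ref{size}), gives
$$|g(z)|\lesssim\varepsilon^{-d}\big(w(z)+\varepsilon W(z)\big)^MW(z)^{-\kappa}.$$
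Take $\varepsilon=w(z)/W(z)$, or let $\varepsilon\to0$ if $w(z)=0$. Since $\kappa\ge d$ and $w\le W$, we obtain $|g|\lesssim w^{M-d}W^{d-\kappa}\le w^{M-\kappa}\le w$.
\end{proof}

\end{document}
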